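\documentclass[journal,11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\begin{document}
\title{Quantum Slepian-Wolf Coding Theorems\\ with and without Classical Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Slepian-Wolf problem for quantum sources is studied in its two standard forms. In the first, $K$ encoders use classical communication freely and the cost is entanglement. We determine the optimal fidelity for an arbitrary source and any $K$, up to an arbitrarily small loss and a shift of the costs that does not depend on the source or its dimension. The converse covers all interactive protocols. This gives a general formula for the {\it second-order} rate region, which we evaluate for i.i.d.\ sources and their countable mixtures. The answer is a trace norm in a Gaussian model, and for classical sources it reduces to the multivariate normal formula of Nomura and Han. In the second form only qubits are sent, and even the first-order region is unknown. We show that the random coding region of Abeyesinghe, Devetak, Hayden and Winter fails to be optimal on an open set of sources. Two qubits with overlap $1-p$ with a maximally entangled state can be compressed separately at rate $O(p^{1/8}\log(1/p))$ each, whereas random coding needs almost one qubit in total.
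\end{abstract}

\section{Introduction}
This paper develops the Slepian-Wolf theory of {\it quantum} sources with several encoders. For classical sources the theory is well understood. Slepian and Wolf \cite{SW} found the first-order region, and Han \cite{Han} found a formula for general sources. Following Hayashi's single-user analysis \cite{Hayashi}, Nomura and Han \cite{NH} and Tan and Kosut \cite{TK} determined the second-order region of i.i.d.\ sources; \cite{NH} also treats general and mixed sources. The analysis in \cite{NH} rests on two lemmas of Han, which bound the error probability from above and below by the probability of one and the same union of events.

There are two standard quantum versions of the problem. In the first, known as multiparty state merging, classical communication is free and entanglement is counted. Horodecki, Oppenheim and Winter \cite{HOW} showed that its first-order region has the Slepian-Wolf form. For {\it one} encoder, one-shot bounds were given by Berta \cite{Berta} and sharpened by Anshu, Berta, Jain and Tomamichel \cite{ABJT}. Abdelhadi and Renes \cite{AR} found the second-order term without side information, and exponents were studied in \cite{BCY,BCRT}. For {\it several} encoders, Dutil and Hayden \cite{DH} and Colomer and Winter \cite{CW} proved one-shot achievability bounds. These treat each subset of encoders separately and add the errors, so they do not determine the rates at a fixed error. The natural replacement for Han's union of events would be a state that is typical for all subsets at once. Such states were conjectured to exist \cite{Dutil,DF}, but Collins \cite{Collins} has recently shown that in general they do not.

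We show that a counterpart of Han's lemmas exists nevertheless. One semidefinite program gives both an achievability bound and a converse, for every source and any number of encoders (Theorem \ref{th:oneshot}). It follows that simultaneous smoothing, although false in general, is true whenever the thresholds are additive over the encoders (Corollary \ref{co:smooth}). We then obtain the second-order region for general, i.i.d.\ and mixed sources (Theorems \ref{th:general}, \ref{th:iid}, \ref{th:mixed}). The evaluation is possible because constraints that are active at the same rate point commute in the limit.

In the second version, the {\it fully quantum} Slepian-Wolf problem, the encoders only send qubits. Abeyesinghe, Devetak, Hayden and Winter \cite{ADHW} gave a random coding region and proved it optimal for separable sources. It is plainly not optimal for a pure entangled source, which the decoder can prepare by itself. But pure sources are exceptional, and for generic classical-quantum sources random coding is known to be optimal \cite{KW}. To our knowledge no better code was known for any source of full rank. We construct one (Theorem \ref{th:shuffle}). Each encoder {\it shuffles} blocks of logarithmic length, and in a neighborhood of a maximally entangled state the resulting rates are close to zero.

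Section \ref{s:pre} fixes the definitions. Sections \ref{s:gen} and \ref{s:iid} treat general and i.i.d.\ sources, Section \ref{s:ex} compares the result with the normal approximation, and Section \ref{s:mix} treats mixed sources. Section \ref{s:fq} concerns coding without classical communication, and Section \ref{s:con} concludes. The longer proofs are in the appendices.

\section{Preliminaries}\label{s:pre}
\subsection{Correlated Sources}
Systems are finite dimensional and logarithms are natural. Encoder $k\in[K]$ holds $A_k$, and the decoder holds side information $B$, which may be trivial. Put $A=A_1\cdots A_K$. A {\it source} is a state $\rho$ on $AB$, with marginals $\rho_X$. It is purified by a unit vector $\psi$ on $ABR$, and unless stated otherwise $R$ is chosen so that $\rho_R>0$. A {\it general source} is any sequence $\boldsymbol\rho=\{\rho_n\}$ of sources.

For $S\subseteq[K]$, let $A_S$ be the systems of the encoders in $S$, and let $\bar S$ denote the system $A_{[K]\setminus S}B$. For $x\in\mathbb R^K$ put $x(S)=\sum_{k\in S}x_k$, and let $\one=(1,\dots,1)$. For a vector $v$, we write $v_X$ for the marginal of $|v\rangle\langle v|$ on $X$. Identity factors are omitted. The logarithm of a state is set to zero on its kernel. We use the standard fact that $v_R\le\rho_R$ if and only if $v=W\psi$ for a contraction $W$ on $AB$.

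\subsection{Codes and the First-Order Rate Region}
Initially, encoder $k$ shares with the decoder a maximally entangled state of rank $c_k$; call the product of these states $\chi_c$. The parties apply local operations and classical communication (LOCC). At the end the decoder should hold all of $AB$, and should share with encoder $k$ a maximally entangled state of rank $d_k$. The target is thus $\Psi=\psi\otimes\chi_d$, and the {\it cost} of encoder $k$ is $\log(c_k/d_k)$, which may be negative.

An LOCC protocol has Kraus operators $\mathsf K_m$ that are tensor products over the $K+1$ parties, with $\sum_m\mathsf K_m^\dagger\mathsf K_m=I$. Its {\it fidelity} is
\begin{equation}\label{eq:F}
F=\Bigl(\sum_m\bigl|\ip{\Psi}{\mathsf K_m(\psi\otimes\chi_c)}\bigr|^2\Bigr)^{1/2},
\end{equation}
and its error is $1-F$. Each amplitude in (\ref{eq:F}) is linear in $\rho$. Hence, for a fixed code, $F$ is a seminorm in $\rho$, bounded on Hermitian operators by the trace norm. Let $F^*(E|\rho)$ be the supremum of $F$ over codes with costs at most $E=(E_1,\dots,E_K)$.

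Put $h(S)=H(AB)-H(\bar S)$, a conditional von Neumann entropy. By \cite{HOW}, the first-order region of the i.i.d.\ source $\{\rho^{\otimes n}\}$ is
\[
\mathcal R=\{a\in\mathbb R^K: a(S)\ge h(S)\text{ for all }S\subseteq[K]\}.
\]

\subsection{$(a,\varepsilon)$-Achievable Rate Region}
\begin{definition}
Let $a\in\mathbb R^K$ and $0\le\varepsilon<1$. A vector $L$ is $(a,\varepsilon)$-achievable for $\boldsymbol\rho$ if there are codes for $\rho_n$, with costs $E^{(n)}$ and fidelities $F_n$, such that
\[
\limsup_{n\to\infty}\frac{E_k^{(n)}-na_k}{\sqrt n}\le L_k\quad(k\in[K]),\qquad
\limsup_{n\to\infty}\,(1-F_n)\le\varepsilon .
\]
The set of such $L$ is denoted by $\mathcal L(a,\varepsilon|\boldsymbol\rho)$.
\end{definition}
A diagonal argument shows that this set is closed.

\section{$(a,\varepsilon)$-Achievable Rate Region for General Sources}\label{s:gen}
Define
\begin{equation}\label{eq:Lambda}
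\Lambda(E|\rho)=\max\bigl\{|\ip{\varphi}{\psi}|:\ \varphi_{A_SR}\le e^{E(S)}\rho_R\ \text{ for all }S\subseteq[K]\bigr\},
\end{equation}
where $\varphi$ ranges over vectors on $ABR$. The constraint for $S=\emptyset$ reads $\varphi_R\le\rho_R$. For $K=1$ this is the optimization behind the partially smoothed min-entropy of \cite{ABJT}. The following lemmas take the place of Han's two lemmas; they are proved in Appendix A.

\begin{lemma}\label{le:direct}
Let $\psi$ be any purification, $W$ a contraction on $AB$, and $\xi=W\psi$. Suppose that for each $S\ne\emptyset$ there are a state $\sigma_S$ on $R$ and an operator $X_S$ on $A_SR$ with
\[
0\le X_S\le e^{E(S)-\gamma}\sigma_S,\qquad \tr X_S\le1,\qquad\|X_S-\xi_{A_SR}\|_1\le\eta .
\]
Then $F^*(E|\rho)\ge|\ip{\xi}{\psi}|-(3^K\eta+2^Ke^{-\gamma/2})^{1/2}$. One message from each encoder to the decoder suffices.
\end{lemma}

\begin{lemma}\label{le:converse}
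Every code with costs at most $E$ satisfies $F\le\Lambda(E|\rho)$.
\end{lemma}

\begin{theorem}\label{th:oneshot}
For every source $\rho$, every $E\in\mathbb R^K$ and every $\gamma>0$,
\[
\Lambda(E-\gamma\one|\rho)-2^{K/2}e^{-\gamma/4}\le F^*(E|\rho)\le\Lambda(E|\rho).
\]
\end{theorem}
\begin{IEEEproof}
The upper bound is Lemma \ref{le:converse}. An optimal $\varphi$ for $\Lambda(E-\gamma\one|\rho)$ has $\varphi_R\le\rho_R$, so $\varphi=W\psi$ for a contraction $W$. Apply Lemma \ref{le:direct} with $X_S=\varphi_{A_SR}$, $\sigma_S=\rho_R$ and $\eta=0$.
\end{IEEEproof}

\begin{theorem}\label{th:general}
For every general source,
\[
\mathcal L(a,\varepsilon|\boldsymbol\rho)=\operatorname{Cl}\Bigl\{L:\ \liminf_{n\to\infty}\Lambda(na+\sqrt nL\,|\rho_n)\ge1-\varepsilon\Bigr\}.
\]
\end{theorem}
\begin{IEEEproof}
If $L$ satisfies the inequality, it is achievable by Theorem \ref{th:oneshot} with $\gamma=n^{1/4}$. If $L$ is achievable, then $L+\delta\one$ satisfies the inequality for every $\delta>0$, by Lemma \ref{le:converse} and the monotonicity of $\Lambda$.
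\end{IEEEproof}

\begin{corollary}\label{co:smooth}
Suppose that for each $S\ne\emptyset$ there is $0\le X_S\le e^{E(S)}\rho_R$ with $\tr X_S\le1$ and $\|X_S-\rho_{A_SR}\|_1\le\eta$. Then for each $\gamma>0$ there is a single vector $\varphi$ such that
\[
|\ip\varphi\psi|\ge1-(3^K\eta+2^Ke^{-\gamma/2})^{1/2},\qquad
\varphi_{A_SR}\le e^{E(S)+|S|\gamma}\rho_R\quad\text{for all }S\subseteq[K].
\]
\end{corollary}
\begin{IEEEproof}
Apply Lemma \ref{le:direct} with $W=I$ at the costs $E+\gamma\one$, and then Lemma \ref{le:converse}.
\end{IEEEproof}

\begin{remark}
The corollary does not conflict with \cite{Collins}, where the thresholds are the entropies of the subsystems and are not additive. Theorem \ref{th:oneshot} also limits the value of interaction, which can help in one-shot merging \cite{YM}. Any protocol can be replaced by a one-way protocol that loses $\delta$ in fidelity and costs $4\log(2^{K/2}/\delta)$ more per encoder.
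\end{remark}

\section{$(a,\varepsilon)$-Achievable Rate Region for i.i.d.\ Sources}\label{s:iid}
Fix $\rho$ and $a\in\mathcal R$. The {\it active} sets are $\mathcal T=\{S\ne\emptyset:a(S)=h(S)\}$. The centered conditional self-information is the observable
\[
j_S=\log\rho_{\bar S}-\log\rho-h(S)
\]
on $AB$. It satisfies $\tr\rho j_S=0$.

We recall the Gaussian model that describes the fluctuations of $\rho^{\otimes n}$ (cf.\ \cite{GVV,KG}). Diagonalize $\rho=\sum_xp_x|x\rangle\langle x|$, including the zero eigenvalues. For each pair with $p_x>p_y$, take an oscillator with annihilation operator $b_{xy}$ in the thermal state $(1-t)\sum_{i\ge0}t^i|i\rangle\langle i|$, where $t=p_y/p_x$. Let $\tau$ be the tensor product of these states. For Hermitian $X,Y$ on $AB$ with mean zero, let $G(X),G(Y)$ be centered, jointly Gaussian real variables with covariance $\sum_{p_x=p_y}p_xX_{xy}Y_{yx}$. Put
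\[
\hat X=G(X)+\sum_{p_x>p_y}\sqrt{p_x-p_y}\,\bigl(X_{xy}b_{xy}+X_{yx}b_{xy}^\dagger\bigr).
\]
Then $\E\tr\tau\hat X\hat Y=\tr\rho XY$. The operators $\hat X,\hat Y$ commute, in the sense of their unitary groups, when this number is real.

\begin{lemma}\label{le:commute}
For $S,T\in\mathcal T$, the number $V_{ST}=\tr\rho j_Sj_T$ is real.
\end{lemma}
\begin{IEEEproof}
By strong subadditivity,
\[
h(S)+h(T)\le h(S\cup T)+h(S\cap T)\le a(S\cup T)+a(S\cap T)=h(S)+h(T).
\]
So equality holds. Write $\bar S=XY$ and $\bar T=YZ$, with $Y$ the common part. Then $I(X:Z|Y)=0$. By \cite{HJPW}, there is a decomposition $Y=\bigoplus_iY_i'\otimes Y_i''$ for which $\rho_{XYZ}=\bigoplus_iq_i\,\rho^{(i)}_{XY_i'}\otimes\rho^{(i)}_{Y_i''Z}$. With $l_U=\log\rho_U$, this gives
\[
l_{YZ}\psi=(l_Y+l_{XYZ}-l_{XY})\psi .
\]
If $U$ is contained in $U'$, then $\ip{l_U\psi}{l_{U'}\psi}$ is real, because $l_{U'}$ commutes with $\rho_{U'}$. Hence $\ip{l_{XY}\psi}{l_{YZ}\psi}$ is real. All other terms of $\ip{j_S\psi}{j_T\psi}$ involve nested systems or constants.
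\end{IEEEproof}

For each value of $G$, we may therefore form the joint spectral projector $\Pi_L$ of the event $\{\hat\jmath_S\le L(S)\text{ for all }S\in\mathcal T\}$. Define
\begin{equation}\label{eq:Phi}
\Phi(a,L|\rho)=\E\,\|\Pi_L\tau\|_1 ,
\end{equation}
and put $\Phi(a,L|\rho)=0$ for $a\notin\mathcal R$. This function is nondecreasing in $L$. Since $\Pi_{L+\delta\one}\to\Pi_L$ strongly as $\delta\downarrow0$, it is also continuous from above.

\begin{theorem}\label{th:iid}
For every $\rho$, every $K$, every $a\in\mathbb R^K$ and $0\le\varepsilon<1$,
\[
\mathcal L\bigl(a,\varepsilon|\{\rho^{\otimes n}\}\bigr)=\{L:\ \Phi(a,L|\rho)\ge1-\varepsilon\}.
\]
\end{theorem}

No rank or nondegeneracy condition is needed. The theorem follows from the next lemma, proved in Appendix B.

\begin{lemma}\label{le:key}
Let $\psi_n=\psi^{\otimes n}$ and $E_n=na+\sqrt nL$.
\begin{enumerate}
\item $\limsup_n\Lambda(E_n|\rho^{\otimes n})\le\Phi(a,L|\rho)$.
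\item Let $a\in\mathcal R$ and $\delta,\eta>0$. There are contractions $W_n$ on $(AB)^n$ and vectors $\xi_n^S$ $(S\neq\emptyset)$ of norm at most one such that, for large $n$,
\[
\operatorname{Re}\ip{W_n\psi_n}{\psi_n}\ge\Phi(a,L|\rho)-\eta,\quad
\|W_n\psi_n-\xi_n^S\|\le\eta,\quad
(\xi_n^S)_{A_SR}\le e^{E_n(S)+\delta\sqrt n}\rho_R^{\otimes n}.
\]
Up to $o(1)$ in norm, $W_n\psi_n$ is a fixed finite linear combination of vectors $u_n^{\otimes n}$ with unit vectors $u_n\to\psi$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{th:iid}]
If $L$ is achievable, then Lemma \ref{le:converse} and part 1 give $\Phi(a,L+\delta\one|\rho)\ge1-\varepsilon$ for all $\delta>0$. Let $\delta\downarrow0$.

Conversely, let $\Phi(a,L|\rho)\ge1-\varepsilon$, so that $a\in\mathcal R$. Apply Lemma \ref{le:direct} at the costs $E_n+2\delta\sqrt n\one$, with $\gamma=\delta\sqrt n$ and $X_S=(\xi_n^S)_{A_SR}$. The limit inferior of the optimal fidelity is at least $\Phi(a,L|\rho)-\eta-(2\cdot3^K\eta)^{1/2}$. Since $\eta$ is arbitrary, $L+2\delta\one$ is achievable. By closedness, so is $L$.
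\end{IEEEproof}

\begin{remark}
For $K=2$ and $h(\{1\})+h(\{2\})<h(\{1,2\})$, the three boundary cases of \cite{NH} reappear, up to exchanging the encoders. At a corner point, $\Pi_L$ projects on $\{\hat\jmath_{\{1\}}\le L_1,\ \hat\jmath_{\{1,2\}}\le L_1+L_2\}$. On the sum-rate face only the second condition remains, and on the unbounded face only the first.
\end{remark}

\section{Comparison with the Normal Approximation and Examples}\label{s:ex}
Let $(Z_S)_{S\in\mathcal T}$ be a centered Gaussian vector with covariance $(V_{ST})$. Put
\[
\Gamma(L)=\Pr\{Z_S\le L(S)\text{ for all }S\in\mathcal T\}=\E\tr\Pi_L\tau .
\]
The classical theory suggests that the limiting fidelity is $\Gamma$. From $\tr\Pi\tau\le\|\Pi\tau\|_1\le(\tr\Pi\tau)^{1/2}$ and Jensen's inequality we get only
\[
\Gamma(L)\le\Phi(a,L|\rho)\le\sqrt{\Gamma(L)} .
\]
Both bounds are attained, so the dispersion matrix does not determine the region.

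\begin{example}
Let $P$ be the support projector of $\rho$, and suppose that $Pj_SP$ commutes with $\rho$ for all $S\in\mathcal T$. Then only oscillators in the vacuum state occur in $\hat\jmath_S$, and
\[
\Phi(a,L|\rho)=\E\sqrt{\Pr\{G_S+Z_S'\le L(S)\text{ for all }S\in\mathcal T\mid G\}} .
\]
Here $G$ and $Z'$ are independent centered Gaussian vectors, with covariances $\tr\rho j_SPj_T$ and $\tr\rho j_S(I-P)j_T$.
\end{example}

\begin{example}
If $\rho$ is diagonal in a product basis, then $Z'=0$ and $\Phi=\Gamma$. For $K=2$ and trivial $B$ this is the formula of \cite{NH} for finite alphabets. If $\rho$ is pure, then $G=0$ and $\Phi=\sqrt\Gamma$. If $K=1$ and $B$ is trivial, then $j_{\{1\}}$ commutes with $\rho$ and $\Phi=\Gamma$, in agreement with \cite{AR}.
\end{example}

\section{$(a,\varepsilon)$-Achievable Rate Region for Mixed Sources}\label{s:mix}
Let $\rho_1,\rho_2,\dots$ be states on $AB$, and let $w$ be a probability distribution on the positive integers. As in \cite{NH}, one expression covers all positions of $a$.

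\begin{theorem}\label{th:mixed}
For the mixed source $\boldsymbol\rho=\{\sum_\theta w_\theta\rho_\theta^{\otimes n}\}$,
\[
\mathcal L(a,\varepsilon|\boldsymbol\rho)=\Bigl\{L:\ \sum_\theta w_\theta\,\Phi(a,L|\rho_\theta)\ge1-\varepsilon\Bigr\}.
\]
\end{theorem}
\begin{IEEEproof}
The fidelity of a code is convex in the source. So the converse follows from Lemma \ref{le:converse}, part 1 of Lemma \ref{le:key}, and dominated convergence.

The fidelity is also Lipschitz in the source. It therefore suffices to reach the fidelity $\sum_\theta w_\theta\Phi(a,L|\rho_\theta)$ when there are $N<\infty$ components, which we may take distinct. Use the purification $\psi_n=\bigoplus_\theta\sqrt{w_\theta}\,\psi_\theta^{\otimes n}$, with reference $\bigoplus_\theta R_\theta^n$. Take $W_{\theta,n}$ and $\xi^S_{\theta,n}$ from Lemma \ref{le:key}, and set them to zero if $a$ is outside the region of $\rho_\theta$.

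Choose an observable on $AB$ whose means under the $\rho_\theta$ are distinct. Let $T_\theta$ be the spectral projectors of its $n$-copy average for disjoint intervals around these means. Then $W_n=\sum_\theta T_\theta W_{\theta,n}T_\theta$ is a contraction. By the law of large numbers and the last statement of Lemma \ref{le:key},
\[
W_n\psi_n=\bigoplus_\theta\sqrt{w_\theta}\,W_{\theta,n}\psi_\theta^{\otimes n}+o(1).
\]
The vector $\xi^S_n=\bigoplus_\theta\sqrt{w_\theta}\,\xi^S_{\theta,n}$ is within $\eta+o(1)$ of $W_n\psi_n$. Its marginal on $A_SR$ is at most $Ne^{E_n(S)+\delta\sqrt n}\sigma$, where $\sigma=\bigoplus_\theta w_\theta(\rho_\theta)_R^{\otimes n}$ is a state. Now apply Lemma \ref{le:direct} as in the proof of Theorem \ref{th:iid}, with $\gamma=\delta\sqrt n-\log N$.
\end{IEEEproof}

\section{Coding without Classical Communication}\label{s:fq}
Let $K=2$ and let $B$ be trivial. Encoder $k$ now applies a channel to $A_k^n$ with output dimension at most $e^{nQ_k}$, and sends the output to the decoder. There is no other communication, and no shared entanglement or randomness. The pair $(Q_1,Q_2)$ is {\it achievable} if the decoder can reproduce $\psi^{\otimes n}$ with fidelity tending to one. The random coding region of \cite{ADHW} is
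\begin{equation}\label{eq:ADHW}
Q_k\ge\tfrac12I(A_k:R)\quad(k=1,2),\qquad Q_1+Q_2\ge\tfrac12\bigl(H(A_1)+H(A_2)+H(A_1A_2)\bigr).
\end{equation}

\begin{theorem}\label{th:shuffle}
There are constants $C,p_0>0$ with the following property. Let $0<p\le p_0$, and let $\rho$ be a state of two qubits with $\langle\chi|\rho|\chi\rangle\ge1-p$, where $\chi=(|00\rangle+|11\rangle)/\sqrt2$. Then $(Q,Q)$ is achievable for $Q=Cp^{1/8}\log(1/p)$.
\end{theorem}

As $p\to0$, the sum-rate bound in (\ref{eq:ADHW}) tends to $\log2$. Hence (\ref{eq:ADHW}) is suboptimal for every state in a neighborhood of $\chi$, and in particular for a set of full-rank states of positive measure. Moreover, the optimal sum rate is continuous at $\chi$.

What the encoders keep must be independent of $R$, which knows where the errors are. Random coding achieves this by destroying the correlation between the kept systems. Shuffling keeps most of that correlation, and hides everything about the errors except the histogram of their patterns. The next lemma, proved in Appendix C, hides the histogram too. Hiding an item among dummies is the idea of the convex-split lemma \cite{ADJ} and of the privacy blanket \cite{BBGN}. The difficulty here is that the encoders cannot prepare correlated dummies.

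\begin{lemma}\label{le:hist}
There is a constant $C_0$ such that the following holds for all small $p>0$. Let $P$ be a distribution on $\mathbb V=\mathbb F_2^2$ with $P(0)\ge1-p$. Put $q=p^{1/8}$ and $\beta=C_0q$, and let $\nu$ be the distribution with mass $q$ at each nonzero point of $\mathbb V$. Let $\ell\to\infty$ and $m=e^{(\beta+o(1))\ell}$, and let $Z=(Z_1,\dots,Z_m)$ be i.i.d.\ with law $P^\ell$ on $\mathbb V^\ell$. Then there is a random $N=(N_1,\dots,N_m)$, independent of $Z$ and taking at most $e^{m\ell(H(\nu)+o(1))}$ values, such that the multiset $\mathsf H=\{Z_i+N_i\}_{i\le m}$ satisfies
\[
\E\|P_{\mathsf H|Z}-P_{\mathsf H}\|_1\to0 .
\]
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{th:shuffle}]
Label the Pauli operators $\sigma_z$ by $z\in\mathbb V$, and let $\chi_z=(\sigma_z\otimes I)\chi$. Expand $\psi=\sum_z\chi_z\otimes r_z$ and put $P(z)=\|r_z\|^2$. Then $P(0)\ge1-p$ and $\rho_R=\sum_z|r_z\rangle\langle r_z|$. Use the same notation for strings $z$. Let $\ell=\lceil\beta^{-1}\log n\rceil$ and $m=\lfloor n/\ell\rfloor$. Divide the source into $m$ blocks of length $\ell$; the fewer than $\ell$ remaining copies are sent directly.

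{\it 1) Dephasing.} In each block, encoder 1 applies a Clifford unitary $U$ and encoder 2 applies its complex conjugate. Each then sends its last $r=\lceil\beta\ell/\log2\rceil$ qubits. The unitaries map $\chi_z$ to $\pm\chi_{f(z)}\otimes\chi_{g(z)}$, where $f$ and $g$ are linear and $g$ describes the $r$ pairs that are sent.

For a uniformly random Clifford unitary and $z\ne0$, the vector $(f(z),g(z))$ is uniform among nonzero vectors, so $\Pr\{g(z)=0\}\le4^{-r}$. Hence we can fix $U$ with
\[
\sum_{z\ne z',\ g(z)=g(z')}\|r_z\|\|r_{z'}\|\le4^{-r}\Bigl(\sum_{x\in\mathbb V}\sqrt{P(x)}\Bigr)^{2\ell}\le e^{-2\beta\ell+2\sqrt{3p}\,\ell}.
\]
This bounds the trace-norm distance between the state of the kept qubits and the reference of one block, and the state
\[
\sum_z|\chi_{f(z)}\rangle\langle\chi_{f(z)}|\otimes|r_z\rangle\langle r_z| .
\]
For small $p$ the bound is $o(1/m)$. So we may make this replacement in all blocks, with total error $o(1)$.

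{\it 2) Noise and shuffling.} Encoder 1 draws $N$ as in Lemma \ref{le:hist} and applies $\sigma_{f(N_i)}$ to block $i$. Then each encoder permutes its $m$ blocks by its own uniform random permutation. These random operations are performed coherently, controlled by registers in superposition, and the registers are sent to the decoder.

Given $Z$ and $N$, the blocks before shuffling are in the states $\chi_{f(Z_i+N_i)}$. Two independent uniform permutations absorb any common permutation of the blocks. So the joint state of the kept systems depends only on $\mathsf H$. By Lemma \ref{le:hist}, the kept systems and the reference are within $o(1)$ in trace norm of a product state whose reference marginal is $\rho_R^{\otimes m\ell}$. The decoder holds the rest of a pure state. By Uhlmann's theorem it can recover $\psi^{\otimes m\ell}$ with fidelity $1-o(1)$.

{\it 3) Rates.} Encoder 2 sends $mr$ qubits and a register of dimension $m!$, for a rate of at most $2\beta+o(1)$. Encoder 1 also sends the register holding $N$, which adds $H(\nu)+o(1)$. Both rates are $O(q\log(1/q))$.
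\end{IEEEproof}

\section{Concluding Remarks}\label{s:con}
With free classical communication, the quantum Slepian-Wolf problem has a one-shot solution as tight as Han's, for any number of encoders. Its second-order region is obtained by replacing a Gaussian probability with a Gaussian trace norm. Unlike \cite{NH}, we have not treated infinite alphabets or continuous mixtures.

Without classical communication, we have shown that random coding is not generically optimal, but we have not determined the rate region. Near a maximally entangled state, the optimal sum rate lies between the centralized rate $H(A_1A_2)$ and $O(p^{1/8}\log(1/p))$. We have not tried to optimize the exponent $1/8$.

\appendices
\section{Proofs of Lemmas \ref{le:direct} and \ref{le:converse}}
Write $c_S=\prod_{k\in S}c_k$ and $d_S=\prod_{k\in S}d_k$.

{\it 1) Direct part.} The expansion over subsets used below is the telescoping argument of \cite{CW,CGB}.

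Fix integers with $c_k/d_k\le e^{E_k}$. Let $M_k$ be independent random matrices, mapping $A_k$ and encoder $k$'s half of $\chi_c$ to $D_k=\mathbb C^{d_k}$. Their entries are independent and uniform on $d_k^{-1/2}\{\pm1,\pm i\}$. Since $\E M_k^\dagger M_k=I$, the operators $\sqrt{\Pr(M_k)}\,M_k$ form a measurement. Encoder $k$ performs it, keeps $D_k$, and announces the outcome. Write $Mv=(\bigotimes_kM_k)(v\otimes\chi_c)$ and $D=D_1\cdots D_K$.

Define maps from $A_k$ to $D_k$ by
\[
\mathcal G_k(X)=M_k(X\otimes I/c_k)M_k^\dagger,\qquad
\mathcal D_k=\E\,\mathcal G_k:\ X\mapsto(\tr X)I/d_k,\qquad
\Delta_k=\mathcal G_k-\mathcal D_k ,
\]
and let $\Delta_S=\bigotimes_{k\in S}\Delta_k$. Expanding $\bigotimes_k(\Delta_k+\mathcal D_k)$ gives
\begin{equation}\label{eq:tele}
\zeta:=\E\bigl\|(M\xi)_{DR}-(I/d_{[K]})\otimes\xi_R\bigr\|_1\le\sum_{S\ne\emptyset}\E\|\Delta_S(\xi_{A_SR})\|_1 .
\end{equation}

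We bound the terms in two ways. First, $\Delta_S$ is a signed sum of $2^{|S|}$ completely positive maps that preserve the trace on average. So $\E\|\Delta_S(X)\|_1\le2^{|S|}\|X\|_1$ for Hermitian $X$.

Second, let $X$ act on $A_k$ and any other system. Let $Y_{ab}$ be the blocks of $X\otimes I/c_k$, and let $g_{ia}$ be the entries of $\sqrt{d_k}M_k$. The $(i,j)$ block of $\Delta_k(X)$ is $d_k^{-1}\sum g_{ia}\bar g_{jb}Y_{ab}$, where the terms with $a=b$ are omitted if $i=j$. The coefficients $g_{ia}\bar g_{jb}$ in each such sum are orthonormal. Hence $\E\|\Delta_k(X)\|_2^2\le\|X\|_2^2/c_k$. By independence, $\E\|\Delta_S(X)\|_2^2\le\|X\|_2^2/c_S$. With inverses taken on the support, H\"older's inequality gives
\[
\E\|\Delta_S(X_S)\|_1\le\sqrt{d_S/c_S}\;\|\sigma_S^{-1/4}X_S\sigma_S^{-1/4}\|_2\le\bigl(e^{E(S)-\gamma}d_S/c_S\bigr)^{1/2}.
\]
The last step uses $\sigma_S^{-1/2}X_S\sigma_S^{-1/2}\le e^{E(S)-\gamma}$ and $\tr X_S\le1$. Insert both bounds in (\ref{eq:tele}). If each $c_k/d_k$ is close enough to $e^{E_k}$, then $\zeta\le3^K\eta+2^Ke^{-\gamma/2}$.

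Let $t=\xi\otimes\chi_d$, with $AB$ located at the decoder. Its marginal on $DR$ is $(I/d_{[K]})\otimes\xi_R$. Uhlmann's theorem and the Powers--St\o rmer inequality give, for each outcome, a contraction $U_M$ at the decoder with
\[
\|M\xi-U_M^\dagger t\|^2\le\|(M\xi)_{DR}-t_{DR}\|_1 .
\]
The decoder applies the contraction $W^\dagger U_M$, completed to an instrument in any way. The corresponding amplitude is
\[
\alpha_M=\ip{\Psi}{W^\dagger U_MM\psi}=\ip{U_M^\dagger t}{M\psi}.
\]
We have $\E\ip{M\xi}{M\psi}=\ip\xi\psi$ and $\E\|M\psi\|^2=1$. By Cauchy--Schwarz,
\[
F\ge(\E|\alpha_M|^2)^{1/2}\ge|\E\alpha_M|\ge|\ip\xi\psi|-\sqrt\zeta .
\]

{\it 2) Converse part.} Assume $F>0$. For a vector $v$ on $ABR$, put $\alpha_m(v)=\ip{\Psi}{\mathsf K_m(v\otimes\chi_c)}$. Define $\varphi$ by
\[
\ip\varphi v=F^{-1}\sum_m\overline{\alpha_m(\psi)}\,\alpha_m(v).
\]
Then $\ip\varphi\psi=F$ and $|\ip\varphi v|^2\le\sum_m|\alpha_m(v)|^2$. It remains to show that $\varphi$ is feasible in (\ref{eq:Lambda}).

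Fix $S\subseteq[K]$. Let $v=x\otimes y$, with $x$ on $A_SR$ and $y$ a unit vector on $\bar S$. Consider the cut with $R$ and the encoders in $S$ on the left, and everyone else on the right. Across this cut $v\otimes\chi_c$ has Schmidt rank at most $c_S$. So does $u_m=\mathsf K_m(v\otimes\chi_c)$, because $\mathsf K_m$ is a product. Write a Schmidt decomposition $u_m=\sum_{i\le c_S}s_i\,x_i\otimes y_i$. The left marginal of $\Psi$ is $\rho_R\otimes I/d_S$, so
\[
|\alpha_m(v)|\le\sum_{i\le c_S}s_i\langle x_i|\rho_R/d_S|x_i\rangle^{1/2}\le\bigl((c_S/d_S)\,\langle u_m|\rho_R|u_m\rangle\bigr)^{1/2}.
\]
The $\mathsf K_m$ do not act on $R$. Summing the squares over $m$ therefore gives $|\ip{\varphi}{x\otimes y}|^2\le e^{E(S)}\langle x|\rho_R|x\rangle$. The supremum of the left side over $y$ is $\langle x|\varphi_{A_SR}|x\rangle$. Hence $\varphi_{A_SR}\le e^{E(S)}\rho_R$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{le:key}}
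{\it 1) The central limit theorem} (cf.\ \cite{GVV}). For Hermitian $X$ on $ABR$ with $\langle\psi|X|\psi\rangle=0$, put $X_n=n^{-1/2}\sum_{i=1}^nX^{(i)}$. On the symmetric Fock space over $\psi^\perp$, with vacuum $\Omega$, let $X_\infty$ be the sum of the creation and annihilation operators of the vector $X\psi$. A Taylor expansion on one copy shows, for any such $X^1,\dots,X^k$, that
\[
\langle\psi_n|e^{iX^1_n}\cdots e^{iX^k_n}|\psi_n\rangle\to
\exp\Bigl(-\tfrac12\sum_l\|X^l\psi\|^2-\sum_{l<l'}\ip{X^l\psi}{X^{l'}\psi}\Bigr)
=\langle\Omega|e^{iX^1_\infty}\cdots e^{iX^k_\infty}|\Omega\rangle .
\]
Call a formal finite linear combination $\mathsf P$ of such products a {\it polynomial}. It defines uniformly bounded operators $\mathsf P_n$ and an operator $\mathsf P_\infty$, and $\langle\psi_n|\mathsf P_n|\psi_n\rangle\to\langle\Omega|\mathsf P_\infty|\Omega\rangle$. The vectors $\mathsf P_\infty\Omega$ are dense. By L\'evy's continuity theorem, the spectral measure of $X_n$ in $\mathsf P_n\psi_n$ converges weakly to that of $X_\infty$ in $\mathsf P_\infty\Omega$.

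{\it 2) The limit algebra.} Let $\mathcal M$ and $\mathcal N$ be the von Neumann algebras generated by the $e^{iX_\infty}$, with $X$ acting on $AB$ and on $R$ respectively. We claim that $\mathcal M=\mathcal N'$.

Araki's duality theorem \cite{Araki} states that the commutant of the algebra generated by the Weyl operators of a closed real subspace is generated by those of its symplectic complement. So it suffices to show that $f\perp\psi$ equals $X\psi$ for a Hermitian $X$ on $AB$ whenever $\ip{Y\psi}{f}$ is real for all Hermitian $Y$ on $R$; the reverse implication is clear.

As $\rho_R>0$, we can write $f=T\psi$ with $T$ on $AB$. In Schmidt bases, $\ip{Y\psi}{f}=\sum_{x,y}\sqrt{p_xp_y}\,Y_{xy}T_{xy}$. This is real for all Hermitian $Y$ only if $PTP$ is Hermitian, where $P$ is the support projector of $\rho$. Then $X=PTP+(I-P)TP+PT^\dagger(I-P)$ is Hermitian and $X\psi=f$. This proves the claim.

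The vectors $X\psi$ with $X$ on $AB$ span $\psi^\perp$ over $\mathbb C$, so $\Omega$ is cyclic for $\mathcal M$. The operators $e^{i\hat X}$ of Section \ref{s:iid} generate the algebra of all essentially bounded functions of $G$ with values in the bounded operators of the oscillators. The state $\E\tr(\tau\,\cdot)$ on this algebra has a faithful GNS representation, and it gives products of the $e^{i\hat X}$ the expectations found in step 1. By uniqueness of the GNS representation, this algebra with this state is isomorphic to $\mathcal M$ with the vacuum state. Regarding $\Pi_L$ as an element of $\mathcal M$, trace-norm duality gives, for $a\in\mathcal R$,
\begin{equation}\label{eq:dual}
\Phi(a,L|\rho)=\sup\{|\ip{W\Omega}{\Pi_L\Omega}|:\ W\in\mathcal M,\ \|W\|\le1\}.
\end{equation}

{\it 3) Two estimates.} Let $r=\lceil n^{1/4}\rceil$. Let $\mathcal E_n$ be the span of the vectors that equal $\psi$ on all but at most $r$ copies (cf.\ \cite{Renner}). Each $\mathsf P_n\psi_n$ is a fixed combination of vectors $u_n^{\otimes n}$ with $\|u_n-\psi\|=O(n^{-1/2})$. In such a vector, the number of copies found orthogonal to $\psi$ has bounded mean. So the distance from $\mathsf P_n\psi_n$ to $\mathcal E_n$ tends to zero.

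Fix $S\neq\emptyset$. Let $Q$ be the projector on the kernel of $\rho_{\bar S}$, and put
\[
\sigma=\rho_{\bar S}+Q,\qquad J^S=\log\sigma-\log\rho_R-h(S).
\]
Then $J^S\psi=j_S\psi$, so $J^S_\infty=(j_S)_\infty$. Also
\[
e^{nh(S)+\sqrt nJ^S_n}=\sigma^{\otimes n}\otimes(\rho_R^{\otimes n})^{-1}.
\]
Write $\{J_n^S\le t\}$ for a spectral projector. We claim that for $v\in\mathcal E_n$ with $\|v\|\le1$, and any $\varphi$ feasible for $\Lambda(E_n|\rho^{\otimes n})$,
\begin{align}
\bigl(\{J^S_n\le t\}v\bigr)_{A_SR}&\le e^{nh(S)+\sqrt nt+o(\sqrt n)}\rho_R^{\otimes n},\label{eq:good}\\
|\ip{\varphi}{\{J^S_n>t\}v}|^2&\le e^{E_n(S)-nh(S)-\sqrt nt+o(\sqrt n)}.\label{eq:bad}
\end{align}

To prove (\ref{eq:good}), write $v=\sum_{|T|\le r}v_T$, where $v_T$ lies in $\psi^\perp$ on each copy in $T$ and equals $\psi$ elsewhere. There are at most $(n+1)^r$ terms, and they are orthogonal. If $\lambda$ is the least eigenvalue of $\sigma$, then $(v_T)_{\bar S}\le\|v_T\|^2\lambda^{-r}\sigma^{\otimes n}$. Hence $v_{\bar S}\le\kappa\sigma^{\otimes n}$, with $\kappa=((n+1)/\lambda)^r=e^{o(\sqrt n)}$.

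Let $P_b$ be the eigenprojector of $\sigma^{\otimes n}$ for the eigenvalue $b$, and let $Q_b=\{\rho_R^{\otimes n}\ge be^{-nh(S)-\sqrt nt}\}$. Then $\{J_n^S\le t\}=\sum_bP_b\otimes Q_b$. The two marginals of the vector $P_bv$ have equal norms, so $\|(P_bv)_{A_SR}\|\le\kappa b$. The left side of (\ref{eq:good}) equals
\[
\sum_bQ_b(P_bv)_{A_SR}Q_b\le\kappa\sum_bbQ_b .
\]
Each $bQ_b$ is at most $e^{nh(S)+\sqrt nt}\rho_R^{\otimes n}$, and the number of eigenvalues $b$ is polynomial in $n$. This proves (\ref{eq:good}).

To prove (\ref{eq:bad}), let $\Sigma$ project on the subspace of $\bar S^n$ in which at most $r$ copies lie in the range of $Q$. Then $\Sigma v=v$, $\Sigma$ commutes with $J^S_n$, and $\tr\Sigma\sigma^{\otimes n}=e^{o(\sqrt n)}$. By feasibility, the marginal of $(\rho_R^{\otimes n})^{-1/2}\varphi$ on $A_SR$ has norm at most $e^{E_n(S)}$. So does its marginal on $\bar S$. The left side of (\ref{eq:bad}) is therefore at most
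\[
\langle\varphi|\Sigma\{J^S_n>t\}|\varphi\rangle
\le e^{-nh(S)-\sqrt nt}\langle\varphi|\Sigma\sigma^{\otimes n}\otimes(\rho_R^{\otimes n})^{-1}|\varphi\rangle
\le e^{E_n(S)-nh(S)-\sqrt nt}\tr\Sigma\sigma^{\otimes n}.
\]

{\it 4) Proof of part 1.} Let $\varphi_n$ be optimal for $\Lambda(E_n|\rho^{\otimes n})$; note that $\|\varphi_n\|\le1$. Suppose first that $a(S)<h(S)$ for some $S$. Then (\ref{eq:bad}) gives $\limsup_n|\ip{\varphi_n}{\psi_n}|\le\|\{J_\infty^S\le t\}\Omega\|$ for every $t$. Letting $t\to-\infty$ shows that the limit is zero.

Now let $a\in\mathcal R$. Take limits along a free ultrafilter on a subsequence that attains the limit superior. Since $\lim|\ip{\varphi_n}{\mathsf P_n\psi_n}|\le\|\mathsf P_\infty\Omega\|$, there is a vector $\varphi$ with
\[
\ip{\varphi}{\mathsf P_\infty\Omega}=\lim\ip{\varphi_n}{\mathsf P_n\psi_n}\quad\text{for all polynomials }\mathsf P .
\]
Let $\mathsf Y$ be a polynomial in observables on $R$. From $(\varphi_n)_R\le\rho_R^{\otimes n}$ we get $\|\mathsf Y_n\varphi_n\|\le\|\mathsf Y_n\psi_n\|$. Testing against the vectors $\mathsf P_n\psi_n$ gives $\|\mathsf Y_\infty\varphi\|\le\|\mathsf Y_\infty\Omega\|$. The map $\mathsf Y_\infty\Omega\mapsto\mathsf Y_\infty\varphi$, extended by zero on the orthogonal complement, is thus a contraction that commutes with $\mathcal N$. By step 2, $\varphi=W\Omega$ for a contraction $W\in\mathcal M$.

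Let $S\in\mathcal T$ and $\delta>0$, and let $w$ lie in the range of $\{J^S_\infty\ge L(S)+2\delta\}$. Choose $\mathsf P$ with $\|\mathsf P_\infty\Omega-w\|\le\eta$. Apply (\ref{eq:bad}) with $t=L(S)+\delta$ to the normalized projection of $\mathsf P_n\psi_n$ on $\mathcal E_n$. With step 1, this gives
\[
|\ip{\varphi}{\mathsf P_\infty\Omega}|\le\|\{J^S_\infty\le t\}\mathsf P_\infty\Omega\|\le\eta .
\]
As $\eta$ is arbitrary, $\varphi\perp w$. This holds for all $\delta>0$ and all $S\in\mathcal T$, so $\Pi_L\varphi=\varphi$. By (\ref{eq:dual}),
\[
\lim|\ip{\varphi_n}{\psi_n}|=|\ip{W\Omega}{\Pi_L\Omega}|\le\Phi(a,L|\rho).
\]

{\it 5) Proof of part 2.} By (\ref{eq:dual}), there is a contraction $W\in\mathcal M$ with $\Pi_LW=W$ and $\operatorname{Re}\ip{W\Omega}{\Omega}\ge\Phi(a,L|\rho)-\eta/3$. Kaplansky's density theorem gives a polynomial $\mathsf P$ in observables on $AB$ with $\|\mathsf P_\infty\|\le1$ and $\|\mathsf P_\infty\Omega-W\Omega\|\le\eta/3$.

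Put $W_n=\mathsf P_n\,g(\mathsf P_n^\dagger\mathsf P_n)$, where $g(x)=\min(1,x^{-1/2})$. This is a contraction on $(AB)^n$. The moments of $\mathsf P_n^\dagger\mathsf P_n$ in $\psi_n$ converge to those of a law on $[0,1]$, and these operators are uniformly bounded. Hence $\|W_n\psi_n-\mathsf P_n\psi_n\|\to0$. This gives the first inequality of part 2 and its last statement.

For $S\in\mathcal T$ put $t_S=L(S)+\delta/2$. Since $\Pi_LW=W$, we have $\|\{J^S_\infty\ge t_S\}\mathsf P_\infty\Omega\|\le\eta/3$. For $S\notin\mathcal T$, choose $t_S$ so large that the same bound holds. Let $v_n$ be the projection of $W_n\psi_n$ on $\mathcal E_n$, and put $\xi^S_n=\{J^S_n\le t_S\}v_n$. Steps 1 and 3 give $\|W_n\psi_n-\xi_n^S\|\le\eta/3+o(1)$. The bound on the marginal follows from (\ref{eq:good}). For $S\notin\mathcal T$ we use here that $E_n(S)-nh(S)$ grows linearly in $n$. \hfill$\blacksquare$

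\section{Proof of Lemma \ref{le:hist}}
Put $s=q^3$, and let $w$ be the distribution with mass $s$ at each nonzero point of $\mathbb V$. We use the same letters $P,\nu,w$ for the $\ell$-fold products. Let $|y|$ be the number of nonzero coordinates of $y\in\mathbb V^\ell$. The constants in $O(\cdot)$ are absolute and do not depend on $C_0$.

{\it 1) The noise.} Divide the indices into a second group of size $m_2=\lceil m^{2/3}\rceil$ and a first group of size $m_1=m-m_2$. For each $e\ne0$ in $\mathbb V^\ell$, draw $n_e$ independently and uniformly from $\{0,\dots,\lfloor m_2w(e)\rfloor\}$. Give the {\it label} $e$ to $n_e$ indices of the second group, in a fixed order. All other indices get the label $0$; let $n_0$ count those in the second group. Thus $n_e\le m_2w(e)/w(0)$ for every $e$.

Let $N_i$ be the label of $i$ plus an independent sample of $\nu$. Conditioning the samples of $\nu$ on a typical set changes the law of $N$ by $o(1)$ in total variation. It leaves at most $4^{\ell m_2}e^{m\ell(H(\nu)+o(1))}$ values, as required. So we may analyze the unconditioned law.

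Let $\tilde Z$ be an independent copy of $Z$. Let $\mathsf H'$ be obtained from $\mathsf H$ by replacing $Z$ with $\tilde Z$ in the second group. Making this replacement in both groups gives a multiset that has law $P_{\mathsf H}$ and is independent of $Z$. We bound the effects of the two replacements in turn.

For a signed measure $\mu$ on $\mathbb V^\ell$ and the law $\mathcal B$ of a random multiset, let $\mu\circ\mathcal B$ be the signed measure obtained by adding one element distributed as $\mu$. Adding further independent elements does not increase the $\ell_1$ norm.

{\it 2) The first group hides the second.} Condition on $Z$, $\tilde Z$ and the labels. Let $m_0$ indices of the first group have $Z_i=0$. They contribute $m_0$ independent samples of $\nu$; let $\mathcal B$ be the law of this multiset. Put $\kappa(y)=\|(\delta_y*\nu-\nu)\circ\mathcal B\|_1$. The density of $(\delta_y*\nu)\circ\mathcal B$ with respect to $\nu\circ\mathcal B$ is the average of $\nu(x+y)/\nu(x)$ over the $m_0+1$ elements $x$. Hence
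\[
\kappa(y)^2\le\frac1{m_0+1}\sum_x\frac{\nu(x+y)^2}{\nu(x)}\le\frac{q^{-|y|}}{m_0+1}.
\]

Let $n_{e,z}$ count the indices of the second group with label $e$ and $Z_i=z$. Define $\tilde n_{e,z}$ in the same way from $\tilde Z$. Cancel common values within each label, and exchange the others one at a time. This shows that the conditional laws of $\mathsf H$ and $\mathsf H'$ differ by at most
\[
\sum_{e,z}|n_{e,z}-\tilde n_{e,z}|\,\kappa(z+e).
\]
Given the labels, $\E|n_{e,z}-\tilde n_{e,z}|\le\sqrt{2n_eP(z)}$. The binomial variable $m_0$ is independent of the second group, and $\E(m_0+1)^{-1}\le(m_1(1-p)^\ell)^{-1}$. Using $|z+e|\le|z|+|e|$, the sum factors over coordinates:
\begin{equation}\label{eq:first}
\E\|P_{\mathsf H|Z}-P_{\mathsf H'|Z}\|_1\le\sqrt{\frac{2m_2}{m_1}}
\left[\frac{(1+3\sqrt{s/q})(1+\sqrt{3p/q})}{\sqrt{(1-p)(1-3s)}}\right]^\ell
=O(m^{-1/6})\,e^{O(q)\ell}.
\end{equation}

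{\it 3) The second group hides the first.} Now let $\mathcal B$ be the law of the contribution of the second group to $\mathsf H'$, averaged over the labels and over $\tilde Z$. An index with label $e$ contributes an element with law $\mu_e=P*\nu*\delta_e$. For $e\neq0$, adding an element with label $e$ instead of label $0$ shifts the uniform count $n_e$ by one. Therefore
\[
\|(\mu_e-\mu_0)\circ\mathcal B\|_1\le\frac{2}{m_2w(e)} .
\]

On one coordinate, $P$ has a convolution inverse $c$, given by a geometric series. For small $p$ it satisfies
\[
\sum_xc(x)=1,\qquad\sum_x|c(x)|\le\frac1{1-2p},\qquad\sum_{x\ne0}|c(x)|\le2p .
\]
For its $\ell$-fold product, again written $c$, we have
\[
\delta_z*\nu-\mu_0=\sum_{e\ne0}c(z+e)(\mu_e-\mu_0).
\]
Consequently,
\[
\kappa'(z):=\|(\delta_z*\nu-\mu_0)\circ\mathcal B\|_1\le\frac2{m_2}\sum_e\frac{|c(z+e)|}{w(e)}.
\]
Exchange the values of $Z$ in the first group for those of $\tilde Z$, as in step 2. The expected cost is at most $\sum_z\sqrt{2m_1P(z)}\,\kappa'(z)$. This sum also factors over coordinates. Separating $e=0$ from $e\ne0$ in each factor gives
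\begin{equation}\label{eq:second}
\E\|P_{\mathsf H'|Z}-P_{\mathsf H}\|_1\le\frac{2\sqrt{2m_1}}{m_2}
\left[\frac{1+\sqrt{3p}}{(1-2p)(1-3s)}+\frac1s\Bigl(2p+\frac{\sqrt{3p}}{1-2p}\Bigr)\right]^\ell
=O(m^{-1/6})\,e^{O(q)\ell}.
\end{equation}
In (\ref{eq:first}) and (\ref{eq:second}) we used $\sqrt{s/q}=\sqrt p/s=q$. Since $m=e^{(C_0q+o(1))\ell}$, both bounds tend to zero once $C_0$ is a large enough absolute constant. \hfill$\blacksquare$

\end{document}
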